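\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}

\title{Zeros of analytic functions with prescribed growth of $p$th means in the unit disc and Jensen's inequality with a variable radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\lambda$ be an arbitrary growth function on $[0,1)$ and let $1\le p\le\infty$. We describe the sequences in the unit disc on which an analytic function $f\not\equiv0$ can vanish when the $p$th means of $\log^+|f|$ are of finite $\lambda$-type. The answer is Jensen's inequality in which the radius is allowed to depend on the argument. For doubling $\lambda$, in particular for every power of $1/(1-r)$, the same condition describes the exact zero sets. We also describe the zeros of functions with $\log^+|f|\in L^p(\D)$ and obtain a sharp quantitative $L^p$ form of the Hayman--Korenblum theorem. All criteria hold for Riesz measures of subharmonic functions.
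\end{abstract}

\section{Introduction and main results}
\subsection{Some results on growth and zero distribution in the disc}

Let $\D$ be the unit disc and $D(z,R)=\{\zeta:|\zeta-z|<R\}$. By $\|\cdot\|_p$ we denote the norm in $L^p(d\theta/2\pi)$, and $1/p+1/q=1$ throughout. For a function $u$ on $\D$ put $m_p(r,u)=\|u(re^{i\theta})\|_p$. If $u$ is subharmonic, $\mu_u$ is its Riesz measure.

MacLane and Rubel \cite{MR}, solving a problem of Zygmund, found the Blaschke products $B$ with bounded $m_2(r,\log|B|)$. Chyzhykov \cite{Ch} characterized the power growth of $m_p(r,u)$, $1<p<\infty$, for all subharmonic $u$ bounded from above, in terms of masses of Carleson boxes. He also gave sufficient conditions for functions of finite order.

For unbounded $f$ the growth is measured by the means of $\log^+|f|$, and the basic question is which zeros are compatible with a given growth. In the plane it is settled by the theorem of Rubel, Taylor and Miles \cite{RT,Mi}: for any growth function $\lambda$, a sequence lies in the zero set of an entire function of finite $\lambda$-type if and only if its Nevanlinna counting function satisfies $N(r)\le A\lambda(Br)$ for some $A,B$. In the disc the arguments of the zeros matter, and the classical answers look different in different ranges of growth. Let $M(r,f)$ be the maximum modulus, and let $Z=(a_n)$ be a sequence in $\D\setminus\{0\}$ with no limit point in $\D$.

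\begin{atheorem}[Shamoyan \cite{Sh}, refining Linden \cite{Li}]
Let $\alpha>1$. Then $Z$ is the zero set of a function with $\log^+M(r,f)=O((1-r)^{-\alpha})$ if and only if the discs $D(z,(1-|z|)/2)$ contain $O((1-|z|)^{-\alpha})$ points of $Z$.
\end{atheorem}

Fix $a\ge2$ and let $\triangle(\xi)=\{z\in\D:|z-e^{i\xi}|\le a(1-|z|)\}$ be a Stolz angle. For a set $F\subset\R/2\pi\mathbb Z$ put $\triangle(F)=\bigcup_{\xi\in F}\triangle(\xi)$.

\begin{atheorem}[Korenblum \cite{Ko}, see {\cite[Ch.~4]{HKZ}}]
$Z$ is the zero set of a function with $\log^+M(r,f)=O(\log\frac e{1-r})$ if and only if
$$\sum_{a_n\in\triangle(F)}(1-|a_n|)\le C\sum_I|I|\log\frac{2\pi e}{|I|}$$
for all finite sets $F$, where $I$ runs over the complementary arcs of $F$.
\end{atheorem}

For other slowly growing majorants see \cite{BM,Se}.

\begin{atheorem}[Hayman and Korenblum \cite{HaKo}]
Let $\lambda$ be positive, continuous, nondecreasing and unbounded on $[0,1)$. The positive zeros of all $f\not\equiv0$ with $\log|f(z)|<\lambda(|z|)$ satisfy the Blaschke condition if and only if $\int_0^1\sqrt{\lambda(t)/(1-t)}\,dt<\infty$.
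\end{atheorem}

These results do not describe the zeros for $\lambda(r)=(1-r)^{-\alpha}$, $0<\alpha\le1$; this gap is discussed in the survey \cite{CS}. Necessary conditions of Blaschke type for such majorants can be found in \cite{BGK,FG}. Khabibullin \cite{Kh06} considered the general problem of finding the lowest growth of a function vanishing on a given sequence (see also \cite[\S2]{CS}). The general criteria of Luecking \cite{Lu} and Khabibullin \cite{Kh04} reduce such questions to the existence of a harmonic majorant, or to inequalities for the Green functions of essentially arbitrary subdomains of $\D$. We are thus led to three problems.
\begin{itemize}
\item[i)] Find one explicit condition on the zeros that is necessary and sufficient for every growth function.
\item[ii)] Do this for the $p$th means of $\log^+|f|$, for all $1\le p\le\infty$.
\item[iii)] Compute the answer for zeros with a simple angular distribution.
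\end{itemize}
Theorems \ref{t:sub} and \ref{t:an} solve the first two, and Theorem \ref{t:stolz} deals with the third.

\subsection{Variable radii and main results}

A \emph{growth function} is a continuous nondecreasing function $\lambda$ on $[0,1)$ with $\lambda(0)=1$. Let $SH_p(\lambda)$ be the class of subharmonic functions $u\not\equiv-\infty$ in $\D$ such that
$$m_p(r,u^+)\le A\lambda(r^\beta),\qquad 0\le r<1,$$
for some $A>0$ and $\beta\in(0,1]$. Let $\A_p(\lambda)$ consist of the analytic functions $f$ with $\log|f|\in SH_p(\lambda)$. Since $1-r^\beta\sim\beta(1-r)$, the constant $\beta$ is the counterpart of the Rubel--Taylor constant $B$. We call $\lambda$ \emph{doubling} if $\lambda(\sqrt r)\le D\lambda(r)$ for some $D$. In this case one can take $\beta=1$.

Below $\mu$ is a locally finite positive measure on $\D$ that vanishes near the origin. A sequence $Z$ is identified with its counting measure.

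A \emph{variable radius} is a $2\pi$-periodic Borel function $\rho(\theta)$ with values in a compact subinterval of $(0,1)$. Let $P$ denote the Poisson integral. We put $\hat\rho=\exp P[\log\rho]$ and
$$N(\rho,\mu)=\int_\D\log^+\frac{\hat\rho(z)}{|z|}\,d\mu(z).$$
For $\rho\equiv r$ this is the Nevanlinna counting function $N(r,\mu)$. Given variable radii $\rho_1,\dots,\rho_m$, not necessarily distinct, we write
$$\nu(r,\theta)=\#\{j:\rho_j(\theta)>r\}.$$

\begin{theorem}\label{t:sub}
Let $\lambda$ be any growth function and $1\le p\le\infty$. A function $u\in SH_p(\lambda)$ with $\mu_u\ge\mu$ exists if and only if there are $A>0$ and $\beta\in(0,1]$ such that
\begin{equation}\label{e:J}
\sum_{j=1}^mN(\rho_j,\mu)\le A\Bigl(m+\int_0^1\|\nu(r,\cdot)\|_q\,d\lambda(r^\beta)\Bigr)
\end{equation}
for all finite families of variable radii. If $\lambda$ is doubling, $u$ can be chosen with $\mu_u=\mu$.
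\end{theorem}

\begin{theorem}\label{t:an}
Let $\lambda$ be any growth function and $1\le p\le\infty$. Some $f\in\A_p(\lambda)$ vanishes on $Z$, with the given multiplicities, if and only if $\mu=Z$ satisfies the condition of Theorem \ref{t:sub}. If $\lambda$ is doubling, $f$ can be chosen to have no other zeros.
\end{theorem}

For $p=\infty$ the right-hand side of \eqref{e:J} is additive in the family, by Fubini's theorem. So a single radius suffices.

\begin{corollary}\label{c:max}
$Z$ lies in the zero set of a function from $\A_\infty(\lambda)$ if and only if there are $A,\beta$ such that
$$\sum_n\log^+\frac{\hat\rho(a_n)}{|a_n|}\le A\int_0^{2\pi}\lambda\bigl(\rho(\theta)^\beta\bigr)\,d\theta$$
for every variable radius $\rho$. For doubling $\lambda$ this condition describes the exact zero sets.
\end{corollary}

{\bf Remark.} For non-doubling $\lambda$ additional zeros may be unavoidable (Example~2). We do not keep track of the constants $A$ and $\beta$, so classes of fixed type, such as Bergman spaces, are not treated.

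\smallskip
Bruna and Ortega-Cerd\`a \cite{BO} described the Riesz measures of subharmonic functions $u\in L^p(\D)$. The next theorem solves the one-sided problem (cf.\ \cite{Be}).

\begin{theorem}\label{t:area}
Let $1<p<\infty$. The measure $\mu$ is the Riesz measure of a subharmonic function $u$ with $u^+\in L^p(\D)$ if and only if there is $A$ such that
\begin{equation}\label{e:area}
\sum_{j=1}^mN(\rho_j,\mu)\le A\biggl(m+\Bigl(\int_0^1\frac{\|\nu(r,\cdot)\|_q^q}{(1-r)^q}\,dr\Bigr)^{1/q}\biggr)
\end{equation}
for all finite families of variable radii. In particular, \eqref{e:area} describes the zero sets of analytic functions with $\log^+|f|\in L^p(\D)$.
\end{theorem}

\subsection{Zeros in unions of Stolz angles}

Condition \eqref{e:J} can be evaluated. For $1<p\le\infty$ and $0<\delta\le1$ put
$$J_\delta(r)=1+\int_0^r\bigl(\lambda(t)^q(1-t)^\delta\bigr)^{\frac1{q+\delta}}\frac{dt}{1-t}.$$

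\begin{theorem}\label{t:stolz}
Let $\lambda$ be doubling, $1<p\le\infty$ and $0<\delta\le1$.
\begin{itemize}
\item[i)] Suppose that the $R$-neighbourhood of $F\subset\R/2\pi\mathbb Z$ has length $O(R^\delta)$. Then for every $u\in SH_p(\lambda)$
$$\int_{\triangle(F)\cap\{|z|\le r\}}(1-|z|)\,d\mu_u(z)=O\bigl(J_\delta(r)^{1+\delta/q}\bigr).$$
\item[ii)] Let $\sigma$ be a probability measure on $\R/2\pi\mathbb Z$ with $\sigma(I)\le C|I|^{1-\delta}$ for all arcs $I$. Let $\mu=\int\mu_\xi\,d\sigma(\xi)$, where $\mu_\xi$ is carried by $\triangle(\xi)$ and, uniformly in $\xi$,
$$\int_{|z|\le r}(1-|z|)\,d\mu_\xi(z)=O\bigl(J_\delta(r)^{1+\delta/q}\bigr).$$
Then $\mu=\mu_u$ for some $u\in SH_p(\lambda)$.
\end{itemize}
\end{theorem}

Taking $F$ finite and $\delta=1$, we obtain the following statement.

\begin{corollary}\label{c:stolz}
Let $\lambda$ be doubling and $1<p\le\infty$. A sequence $Z$ contained in finitely many Stolz angles is the zero set of a function from $\A_p(\lambda)$ if and only if
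$$\sum_{|a_n|\le r}(1-|a_n|)=O\bigl(J_1(r)^{2-1/p}\bigr).$$
\end{corollary}

{\bf Remark.} All such zero sets are Blaschke sequences exactly when $J_1$ is bounded. For $p=\infty$ this is the integral condition of Theorem~C. For $\lambda(r)=(1-r)^{-\alpha}$ the bound in the corollary is $O(1)$ if $\alpha<1/q$, and $O(\log^{2-1/p}\frac e{1-r})$ if $\alpha=1/q$. If $\alpha>1/q$, it means that the number of zeros in $|z|\le r$ is $O((1-r)^{-\alpha-1/p})$, the same condition as in \cite[Theorem 3]{Ch}.

\smallskip
Our starting point is the duality with Jensen and Arens--Singer measures, which we take from Khabibullin's work \cite{Kh04}. The main new step is Lemma~\ref{l:key}. It dominates an arbitrary Jensen potential by an average of the explicit functions $\log^+(\hat\rho/|z|)$, with control of the $L^q$ norms at every level. The integral estimated there is of Marcinkiewicz type; for the role of such integrals in the study of harmonic measure see \cite{JM}.

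\section{Jensen potentials and their decomposition}

We identify the point $e^{-y+ix}\in\D$ with $x+iy$. Functions and measures on $\D\setminus\{0\}$ then become $2\pi$-periodic objects on the upper half-plane. Integrals of periodic functions against periodic measures are taken over one period. With $h=\log(1/\rho)$ we have
$$Ph(x+iy)=\frac y\pi\int_\R\frac{h(t)\,dt}{(t-x)^2+y^2},\qquad N(\rho,\mu)=\int(y-Ph)^+\,d\mu.$$
In this section $c,C$ are positive absolute constants, unless a parameter is indicated.

An \emph{Arens--Singer measure} is a probability measure $\omega$ with compact support in $\D$ such that $\int H\,d\omega=H(0)$ for all $H$ harmonic in $\D$. Its potential
$$g_\omega(z)=\int\log|1-\zeta/z|\,d\omega(\zeta)$$
vanishes near $\partial\D$, and $g_\omega(z)\le\log(1/|z|)$ by the maximum principle. If $g_\omega\ge0$, then $\omega$ is a \emph{Jensen measure}. For $u$ subharmonic in $\D$ and harmonic near $0$, the Riesz decomposition gives
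\begin{equation}\label{e:PJ}
\int u\,d\omega=u(0)+\int g_\omega\,d\mu_u.
\end{equation}

Let $\G$ be the class of $2\pi$-periodic subharmonic functions $g$ in $\C$ such that $0\le g(x+iy)\le y^+$, and $g=0$ for $y\le\ve$ with some $\ve=\ve(g)>0$. For every Arens--Singer measure, $g_\omega^+\in\G$. Conversely, each $g\in\G$ equals $g_\omega$, where the Jensen measure $\omega$ is the Riesz measure of $g+\log|z|$ in $\D$. For $g\in\G$, $x\in\R$ and $s>0$ put
$$V_g(s)=\frac1s\|g(\cdot+is)\|_q,\qquad \tau(x,s)=\frac2{\pi s}\int_0^\pi g(x+se^{i\theta})\sin\theta\,d\theta.$$

\begin{proposition}\label{p:1}
Let $g\in\G$, and let $\omega$ be its Riesz measure in the plane. Then:

a) $V_g$ is nondecreasing, and $\|\tau(\cdot,s)\|_q\le V_g(s)\le1$.

b) $\tau(x,s)=2\int_\C\bigl(|w-x|^{-2}-s^{-2}\bigr)^+\Im w\,d\omega(w)$. In particular, $\tau$ is nondecreasing in $s$.

c) $g(w)\le C\tau(x,s)\Im w$ if $|w-x|\le s/2$ and $\Im w>0$.

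d) $g(x+is)\le3\int_\C\log^+\frac{4s}{|w-x+is|}\,d\omega(w)$. Consequently, $\omega(D(x,5s))\ge cs\,\tau(x,s)$.

e) $\int_{y\le s}P\phi\,d\omega\le CV_g(2s)\|\phi\|_p$ for every periodic $\phi\ge0$.
\end{proposition}

\begin{proof}
a) The means $\|g(\cdot+is)\|_q$ of a nonnegative subharmonic function are convex in $s$, and here they vanish for small $s$. So $V_g$ is nondecreasing. The bound for $\tau$ follows from Minkowski's inequality.

b) This is Carleman's formula for a function vanishing near the real axis.

c) The function $g$ vanishes on the diameter of the half-disc $|w-x|<s$, $\Im w>0$. For $|w-x|\le s/2$ the Poisson kernel of the semicircle is at most $Cs^{-1}\Im w\sin\theta$.

d) Since $g(x-is)=0$, by Jensen's formula the integral in d) is the mean of $g$ over $\partial D(x-is,4s)$. The Poisson kernel of this disc at $x+is$ is at most $3$. The integrand is at most $\log4$ on the support of $\omega$, and this gives the second assertion.

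e) Let $H=P\phi$. Take a smooth $\chi(y)\ge0$ equal to $1$ for $y\le s$ and to $0$ for $y\ge2s$, with $|\chi'|\le C/s$ and $|\chi''|\le C/s^2$. As $|\partial_yH|\le H/y$,
$$\int H\chi\,d\omega=\frac1{2\pi}\iint g\,\Delta(H\chi)\,dx\,dy\le\frac C{s^2}\int_s^{2s}\!\!\int_0^{2\pi}gH\,dx\,dy.$$
Now apply H\"older's inequality and a).
\end{proof}

The next lemma says that if $\tau$ changes little near a scale $R$, then on average it keeps its size down to a much smaller scale.

\begin{lemma}\label{l:loc}
Let $g\in\G$, $a=\tau(x,R/8)>0$ and $b=\tau(x,8R)$. There is $s$ such that
$$0<s\le CR\Bigl(1-\frac ab\Bigr),\qquad\int_{x-2R}^{x+2R}\tau(t,s)^{1/2}\,dt\ge cRa^{1/2}.$$
\end{lemma}

\begin{proof}
If $b>2a$, take $s=6R$. For $|t-x|\le2R$, part c) with centre $t$ gives $a\le C\tau(t,6R)$, as required.

Let $b\le2a$ and $Q=D(x,R)$. By d) and b),
$$\omega(Q)\ge c_1Ra,\qquad\int_Q\Im w\,d\omega\le\tfrac23R^2\bigl(\tau(x,2R)-\tau(x,R)\bigr)\le\tfrac23R^2(b-a).$$
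In particular $b>a$. Put $s=\min\{2R,\,3R(b-a)/(c_1a)\}$. By Chebyshev's inequality, or trivially if $s=2R$, the set $Q'=Q\cap\{\Im w\le s/2\}$ satisfies $\omega(Q')\ge c_1Ra/2$.

If $w=\xi+i\eta\in Q'$, $\eta>0$, and $|t-\xi|\le\eta$, then $|t-x|\le2R$ and $|w-t|^{-2}-s^{-2}\ge1/(4\eta^2)$. Hence b) yields
$$\int_{x-2R}^{x+2R}\tau(t,s)\,dt\ge\omega(Q')\ge c_1Ra/2.$$
On the other hand, $g(w)\le Cb\Im w$ in the half-disc $|w-x|\le4R$ by c). So $\tau(t,s)\le Ca$ on the interval of integration. The two estimates together prove the lemma.
\end{proof}

\begin{lemma}\label{l:key}
For every $g\in\G$ there are periodic Borel functions $h_t$, $0<t\le1$, with values in a compact subinterval of $(0,\infty)$, such that
\begin{gather}
\liminf_{m\to\infty}\frac1m\sum_{j=1}^m\bigl(y-Ph_{j/m}(x+iy)\bigr)^+\ge c\,g(x+iy),\qquad y>0,\label{e:key1}\\
\Bigl\|\frac1m\sum_{j=1}^m\chi_{\{h_{j/m}<s\}}\Bigr\|_q\le CV_g(Cs),\qquad0<s\le c,\ m\ge1.\label{e:key2}
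\end{gather}
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the Hardy--Littlewood maximal operator on $\R$. Define
$$\Gamma_s=\bigl(\mathcal M[\tau(\cdot,s)^{1/2}]\bigr)^2,\qquad h_t^*(\xi)=\min\bigl\{1,\inf\{s:\Gamma_s(\xi)>t\}\bigr\}.$$
The function $\Gamma_s$ is lower semicontinuous, increases with $s$, and vanishes for $s\le\ve(g)$. Thus $h_t^*$ is Borel and $\min\{1,\ve(g)\}\le h_t^*\le1$. If $h_t^*(\xi)<s\le1$, then $t<\Gamma_s(\xi)$. The maximal theorem in $L^{2q}$, where $2q\ge2$, and part a) therefore give
\begin{equation}\label{e:key3}
\Bigl\|\frac1m\sum_{j=1}^m\chi_{\{h^*_{j/m}<s\}}\Bigr\|_q\le\|\Gamma_s\|_q\le C\|\tau(\cdot,s)\|_q\le CV_g(s),\qquad s\le1.
\end{equation}

Fix $z=x+iy$ with $g(z)>0$. Put $R_k=8^ky$ and $\tau_k=\tau(x,R_k)$. The sequence $\tau_k$ is nondecreasing, and $\tau_1\ge cg(z)/y$ by c). For $k\ge2$, Lemma \ref{l:loc} with $R=R_k$ provides $s_k$ such that
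$$s_k\le CR_k\Bigl(1-\frac{\tau_{k-1}}{\tau_{k+1}}\Bigr),\qquad\int_{x-2R_k}^{x+2R_k}\tau(t,s_k)^{1/2}\,dt\ge cR_k\tau_{k-1}^{1/2}.$$
Let $L_k=R_k(\tau_{k-1}/\tau_1)^{1/2}\ge R_k$. If $|\xi-x|\le L_k$, averaging over $[\xi-3L_k,\xi+3L_k]$ shows that $\Gamma_{s_k}(\xi)\ge c\tau_1\ge c_2g(z)/y$. We may assume that $c_2\le1$.

Consequently, for $t<c_2g(z)/y$ we have $h_t^*\le s_k$ on $[x-L_k,x+L_k]$ for all $k\ge2$. Since $L_k\uparrow\infty$,
\begin{align*}
\int_\R\frac{h_t^*(\xi)\,d\xi}{(\xi-x)^2+y^2}&\le\frac{\pi s_2}y+\sum_{k\ge3}\frac{2s_k}{L_{k-1}}
\le C+C\sum_{k\ge3}\Bigl(1-\frac{\tau_{k-2}}{\tau_{k+1}}\Bigr)\Bigl(\frac{\tau_1}{\tau_{k-2}}\Bigr)^{1/2}\\
&\le C+2C\tau_1^{1/2}\sum_{k\ge3}\bigl(\tau_{k-2}^{-1/2}-\tau_{k+1}^{-1/2}\bigr)\le7C.
\end{align*}
Here we used $1-v\le2(1-\sqrt v)$ and the fact that the last sum telescopes.

Thus $Ph_t^*(z)\le C_1y$ whenever $t<c_2g(z)/y$. Put $h_t=h_t^*/(2C_1)$. Then at least $mc_2g(z)/y-1$ terms of the sum in \eqref{e:key1} are not less than $y/2$. This proves \eqref{e:key1}, and \eqref{e:key2} follows from \eqref{e:key3}.
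\end{proof}

We shall also need majorants that detect the size of $V_g$. Let
$$E(w,n)=(1-w)e^{w+\dots+w^n/n},\qquad X(z,\zeta)=\frac{1-|\zeta|^2}{1-z\bar\zeta}.$$

\begin{lemma}\label{l:maj}
Let $\omega$ be an Arens--Singer measure, $g=g_\omega^+$ and $s>0$. In each of the following cases there is a continuous $K_s\ge0$ on $\D$ with $\int K_s\,d\omega\ge V_g(s)$ and with the stated bounds.

a) If $\omega$ is a Jensen measure: $m_p(r,K_s)\le C$, and $K_s(z)=0$ for $|z|\le e^{-3s}$.

b) If $s\le1$ and $n\ge1$ is a given integer: $m_p(r,K_s)\le C(n)\min\{1,(s/(1-r))^n\}$.
\end{lemma}

\begin{proof}
Choose a periodic $\psi\ge0$ with $\|\psi\|_p\le2$ and $\frac1{2\pi}\int_0^{2\pi}g(x+is)\psi(x)\,dx\ge sV_g(s)$. In case a) put
$$K_s(w)=\frac3{2\pi s}\int_\R\psi(x)\log^+\frac{4s}{|w-x+is|}\,dx,\qquad\Im w>0.$$
The assertions follow from Proposition \ref{p:1}\,d), Fubini's theorem and Minkowski's inequality.

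In case b) we work in the disc. For $z\ne0$ the function $\log|E(X(\zeta,z),n)|-\log|\zeta-z|$ is harmonic in $\zeta$. Hence
$$g_\omega(z)=\int\log|E(X(\zeta,z),n)|\,d\omega(\zeta)-\log E(1-|z|^2,n).$$
We have $\log|E(w,n)|\le C(n)|w|^{n+1}$ for all $w$. For $|z|\ge1/e$ we also have
$$-\log E(1-|z|^2,n)\le e^2(1-|z|^2)^{n+1},\qquad 1-|z|^2\le2|X(\zeta,z)|.$$
So $g(z)\le C(n)\int|X(\zeta,z)|^{n+1}d\omega(\zeta)$, and we can take
$$K_s(\zeta)=\frac{C(n)}{2\pi s}\int_0^{2\pi}\psi(x)\,|X(\zeta,e^{-s+ix})|^{n+1}dx.$$
By Minkowski's inequality, $m_p(r,K_s)\le C(n)s^n(1-re^{-s})^{-n}$, which gives b).
\end{proof}

\section{Proofs}

From now on constants may depend on the data of the statement being proved, but not on test functions or variable radii. We begin with a version of the duality principle of \cite{Kh04} for a convex set of majorants.

\begin{lemma}\label{l:dual}
Let $U$ be subharmonic in $\D$ with $\mu_U=\mu$ and $U(0)=0$. Let $\mathcal K$ be a convex set of nonnegative continuous functions on $\D$, bounded in $L^1_{\rm loc}$. Suppose that for every Jensen measure (respectively, Arens--Singer measure) $\omega$ there is $K\in\mathcal K$ with
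$$\int g_\omega^+\,d\mu\le\int K\,d\omega+A.$$
Then there are a subharmonic (respectively, harmonic) function $w\not\equiv-\infty$ and $K_n\in\mathcal K$ such that $U+w\le\liminf K_n+A+1$ almost everywhere.
\end{lemma}

\begin{proof}
Let $\mathcal W$ be the cone of continuous subharmonic (respectively, harmonic) functions in $\D$ that vanish at $0$. Fix $R<1$. Consider the continuous functions $\varphi$ on $\overline{D(0,R)}$ such that $\varphi>U+w-K$ there for some $w\in\mathcal W$ and $K\in\mathcal K$. They form a nonempty convex set. It is open, since $U$ is upper semicontinuous, and it is stable under adding nonnegative continuous functions.

Suppose that this set does not contain the constant $A+1$. The Hahn--Banach theorem then gives a probability measure $\omega$ on $\overline{D(0,R)}$ with $\int\varphi\,d\omega\ge A+1$ for all such $\varphi$. Approximating $U$ from above, we get
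$$\int(U+w-K)\,d\omega\ge A+1,\qquad w\in\mathcal W,\ K\in\mathcal K.$$
As $\mathcal W$ is a cone, $\int w\,d\omega\ge0$ for $w\in\mathcal W$. So $\omega$ is an Arens--Singer measure. In the subharmonic case it is a Jensen measure, as one sees by taking $w(\zeta)=\max\{\log|1-\zeta/z|,-n\}$. By \eqref{e:PJ}, $\int U\,d\omega\le\int g_\omega^+d\mu$, and we have a contradiction with the hypothesis.

Thus for $R_n\uparrow1$ there are $w_n\in\mathcal W$ and $K_n\in\mathcal K$ with $U+w_n<K_n+A+1$ in $D(0,R_n)$. The functions $w_n^+$ are bounded in $L^1_{\rm loc}$, so the $w_n$ are locally uniformly bounded above. Also $w_n(0)=0$. By the compactness theorem for subharmonic functions \cite[Theorem 3.2.12]{Ho}, a subsequence converges in $L^1_{\rm loc}$ and almost everywhere to the required $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sub}]
Put $\ell(s)=\lambda(e^{-s})$. We show that both conditions of the theorem are equivalent to the following one: there are $A>0$ and $B\ge1$ such that
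\begin{equation}\label{e:T}
\int g\,d\mu\le A\Bigl(1+\int_0^\infty V_g(Bs)\,|d\ell(s)|\Bigr),\qquad g\in\G.
\end{equation}
None of the three conditions changes when $\lambda(r)$ is replaced by $\lambda(r^\beta)$. So we may take $\beta=1$ in a hypothesis.

Let $y_j=\sup\{s>0:\ell(s)\ge2^j\}$, where $\sup\varnothing=0$. Then $y_0=\infty$, $y_j\downarrow0$, and $\ell(y_j)=2^j$ if $0<y_j<\infty$. For any nondecreasing $V:[0,\infty)\to[0,1]$ with $V(0)=0$,
\begin{equation}\label{e:blocks}
\frac12\sum_{j\ge1}2^jV(y_j)\le\int_0^\infty V\,|d\ell|\le1+\sum_{j\ge1}2^jV(y_j).
\end{equation}
Moreover, $\sum_{y_j\ge s}2^j\le2\ell(s)$ for $s>0$.

\smallskip
{\it Equivalence of \eqref{e:J} and \eqref{e:T}.} Given $\rho_j=e^{-h_j}$, the function
$$g=\frac1m\sum_{j=1}^m(y-Ph_j)^+,$$
extended by zero to $y\le0$, belongs to $\G$. On the line $y=s$,
$$(s-Ph_j)^+\le P[(s-h_j)^+]\le sP\chi_{\{h_j<s\}}.$$
Hence $V_g(s)\le\frac1m\|\nu(e^{-s},\cdot)\|_q$, and \eqref{e:T} implies \eqref{e:J} with $\beta=1/B$.

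Conversely, given $g\in\G$, apply \eqref{e:J} to the radii $\rho_j=\exp(-h_{j/m})$ from Lemma~\ref{l:key}. By Fatou's lemma, \eqref{e:key1} and \eqref{e:key2},
$$c\int g\,d\mu\le A\Bigl(1+\ell(c)+C\int_0^cV_g(Cs)\,|d\ell(s)|\Bigr),$$
which is \eqref{e:T}.

\smallskip
{\it Necessity.} Let $\mu_u\ge\mu$ and $m_p(r,u^+)\le A\lambda(r)$. After a Poisson modification in a small disc we may assume that $u$ is harmonic near $0$. Let $g=g_\omega\in\G$, with $\omega$ carried by $\{y\ge\ve\}$. By \eqref{e:PJ} it suffices to estimate $\int u^+d\omega$.

Split the disc into the sets $S_j=\{2y_{j+1}<y\le2y_j\}$, $j\ge0$, where $S_0$ contains the origin. Put $t_j=\max\{y_{j+1},\ve/2\}$ and $\phi_j(x)=u^+(x+it_j)$. Then $\|\phi_j\|_p\le2^{j+1}A$. For $y\ge2t_j$ the Poisson kernel at height $y-t_j$ is at most twice that at height $y$. So $u^+\le2P\phi_j$ on $S_j\cap\operatorname{supp}\omega$. We have $\int P\phi_0\,d\omega=\|\phi_0\|_1\le2A$, and Proposition \ref{p:1}\,e) applies for $j\ge1$. Therefore
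$$\int u^+d\omega\le4A+CA\sum_{j\ge1}2^jV_g(4y_j).$$
In view of \eqref{e:blocks}, this gives \eqref{e:T}.

\smallskip
{\it Sufficiency.} By \eqref{e:T} and \eqref{e:blocks}, with a new constant $A$,
$$\int g\,d\mu\le A+A\sum_{j\ge1}2^jV_g(By_j),\qquad g\in\G.$$
For each $g$ only finitely many terms are nonzero. Take any subharmonic $U$ with $\mu_U=\mu$ and $U(0)=0$. Given a Jensen measure $\omega$, let $K=A\sum2^jK_{By_j}$, where the sum is over those terms for $g=g_\omega$, and the $K_s$ come from Lemma \ref{l:maj}\,a). Then $\int g_\omega\,d\mu\le A+\int K\,d\omega$, and
$$m_p(e^{-s},K)\le C\sum_{3By_j\ge s}2^j\le2C\ell(s/(3B)).$$
Apply Lemma \ref{l:dual} to the set of all nonnegative continuous $K$ obeying this bound. We get $u=U+w$ with $\mu_u\ge\mu$. By Fatou's lemma, $m_p(r,u^+)\le C\lambda(r^{1/(3B)})$ for almost all $r$, and by monotonicity of the means this holds for all $r$.

Now let $\lambda$ be doubling, and let $\omega$ be an Arens--Singer measure. The terms with $By_j>1$ can be absorbed in the constant $A$. For the others use Lemma \ref{l:maj}\,b) with $n\ge2\log_2D$. With $t=1-r$ we obtain
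$$m_p(r,K)\le C\sum_{y_j\ge t}2^j+C\sum_{0<y_j<t}2^j(y_j/t)^n.$$
If $0<y_j<t$, then $\ell(t)<2^j=\ell(y_j)\le D(t/y_j)^{n/2}\ell(t)$. So the second sum is at most
$$D^2\ell(t)^2\sum_{2^j>\ell(t)}2^{-j}\le2D^2\ell(t).$$
Thus $m_p(r,K)\le C\ell(1-r)\le C\lambda(r)$. The harmonic case of Lemma \ref{l:dual} gives $u\in SH_p(\lambda)$ with $\mu_u=\mu$.
\end{proof}

{\bf Remark.} For $p=1$ constant radii suffice, and \eqref{e:J} is equivalent to $N(r,\mu)\le A\lambda(r^\beta)$, as in the plane. Indeed, if this holds with $\beta=1$, then $\int_{S_j}y\,d\mu\le2^{j+2}A$, while $g\le yV_g(2y_j)$ on $S_j$ for $j\ge1$. This gives \eqref{e:T}.

\smallskip
To pass to analytic functions when $\lambda$ is not doubling, we must replace $w$ by the logarithm of a modulus with only a bounded loss. Let $w^\circ(z)$ be the mean of $w$ over the circle $\partial D(z,(1-|z|)/2)$. The proof of the next lemma combines local atomization, in the spirit of \cite{Yu}, with the removal of a measure of bounded density, in the spirit of \cite{Lu}.

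\begin{lemma}\label{l:atom}
For every subharmonic $w\not\equiv-\infty$ in $\D$ there is an analytic function $f_1\not\equiv0$ with $\log|f_1|\le w^\circ+C$.
\end{lemma}

\begin{proof}
Write $L_\kappa(z)=\int\log|z-\zeta|\,d\kappa(\zeta)$. We first prove a local statement. \emph{For any finite positive measure $\kappa$ on $\overline\D$ there are a monic polynomial $Q$ and a positive measure $\eta$ on the circle $|z|=40$, of density at most $3$ with respect to $d\theta/2\pi$, such that $\log|Q|+L_\eta=L_\kappa$ for $|z|\ge40$.}

Let $M$ be the mass of $\kappa$. If $M<2$, take $Q=1$ and let $\eta$ be the balayage of $\kappa$ onto the circle. Otherwise put $n=[M]-1$ and $\kappa'=n\kappa/M$. Let $Q$ be the polynomial part at infinity of
$$\Psi(z)=z^n\exp\int\log(1-\zeta/z)\,d\kappa'(\zeta),\qquad|z|>1.$$
We have $(|z|-1)^n\le|\Psi|\le(|z|+1)^n$. Cauchy's formula on $|z|=2$ shows that $|Q/\Psi-1|\le3^{-n}/4\le1/12$ for $|z|\ge10$. Hence, for $|z|>10$ and $\theta=\arg z$,
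$$\log|Q|-L_{\kappa'}=\sum_{k\ne0}c_k(10/|z|)^{|k|}e^{ik\theta},\qquad|c_k|\le1/10.$$
For $|z|\ge40$ this is the potential of the density $\psi=-2\sum|k|4^{-|k|}c_ke^{ik\theta}$ on the circle $|z|=40$, and $|\psi|<1/5$. The measure $\kappa-\kappa'$ has mass in $[1,2)$, so its balayage onto that circle has density between $39/41$ and $82/39$. Subtracting $\psi$ from this density, we get $\eta$.

Now choose a hyperbolically separated sequence $(z_k)$ such that the discs $B_k=D(z_k,(1-|z_k|)/400)$ cover $\D$. Put $D_k=D(z_k,(1-|z_k|)/10)$, and write $\mu_w=\sum\kappa_k$ with $\kappa_k\ge0$ carried by $B_k$. After rescaling, the local statement gives $Q_k$ and $\eta_k$ such that $v_k=\log|Q_k|+L_{\eta_k}-L_{\kappa_k}$ vanishes outside $D_k$. By the maximum principle, in $D_k$ the function $v_k$ does not exceed the Green potential of $\kappa_k$. Since $\operatorname{diam}D_k\le(1-|z|)/2$ for $z\in D_k$,
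$$v_k(z)\le\int\log^+\frac{1-|z|}{2|z-\zeta|}\,d\kappa_k(\zeta).$$
By Jensen's formula, $w_1=w+\sum v_k\le w^\circ$ almost everywhere. The sum is locally finite, and the Riesz measure of $w_1$ is $\eta=\sum\eta_k$ plus a locally finite sum of unit masses.

As $\sum(1-|z_k|)^2<\infty$, the canonical integral
$$\Phi(z)=\int\log|E(X(z,\zeta),1)|\,d\eta(\zeta)$$
is subharmonic with Riesz measure $\eta$. Hence $w_1-\Phi=\log|f_1|$ almost everywhere for an analytic $f_1$. It remains to bound $\Phi$ from below.

Let $b(z,\zeta)=|z-\zeta|/|1-z\bar\zeta|$ and $\phi(t)=\log t+(1-t^2)/2$. We have $|1-X|=|\zeta|b$ and
$$\Re X=\frac{1-|\zeta|^2}2\Bigl(1+\frac{1-|z\zeta|^2}{|1-z\bar\zeta|^2}\Bigr)\ge\frac{1-|\zeta|^2}2+\frac{1-b^2}2.$$
So $\log|E(X,1)|\ge\phi(b(0,\zeta))+\phi(b(z,\zeta))$. Since $|\phi(t)|\le C(1-t^2)^2\log(e/t)$ and the $\eta_k$ have bounded densities,
$$\int|\phi(b(z,\zeta))|\,d\eta(\zeta)\le C\sum_k\bigl(1-b(z,z_k)^2\bigr)^2\le C$$
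uniformly in $z$, by the separation of $(z_k)$. Thus $\Phi\ge-C$. The required inequality follows almost everywhere, and then everywhere because $w^\circ$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:an}]
Necessity is contained in Theorem \ref{t:sub}. For sufficiency, let $f_0$ be any analytic function with zero sequence $Z$. Theorem \ref{t:sub} gives $u=\log|f_0|+w\in SH_p(\lambda)$ with $w$ subharmonic. If $\lambda$ is doubling, we can choose $w$ harmonic, and then $f=f_0e^{w+i\tilde w}$ has zero sequence $Z$.

In the general case put $f=f_0f_1$, with $f_1$ from Lemma \ref{l:atom}. Then $\log|f|\le u^\circ+C$. Minkowski's inequality gives
$$m_p(r,\log^+|f|)\le m_p\Bigl(\frac{1+r}2,u^+\Bigr)+C.$$
Since $(1+r)/2\le r^{1/4}$ for $r\ge1/2$, we conclude that $f\in\A_p(\lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:area}]
For nondecreasing $V$ with $0\le V\le1$ put
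$$\|V\|_*=\Bigl(\sum_{k\ge0}2^{k(q-1)}V(2^{-k})^q\Bigr)^{1/q}.$$
Note that $1+\|V(B\,\cdot)\|_*\asymp1+\|V\|_*$ for fixed $B$. If $W(s)=\frac1m\|\nu(e^{-s},\cdot)\|_q$, the right-hand side of \eqref{e:area} is comparable to $m(1+\|W\|_*)$.

{\it Necessity.} Apply Theorem \ref{t:sub} with $\lambda(r)=1+m_p(r,u^+)-u^+(0)$. Here $\sum2^{-k}\ell(2^{-k})^p<\infty$, so by H\"older's inequality
$$\int_0^\infty W(Bs)\,|d\ell(s)|\le C+\sum_{k\ge0}\ell(2^{-k-1})W(2^{-k}B)\le C(1+\|W\|_*).$$

{\it Sufficiency.} As before, \eqref{e:area} and Lemma \ref{l:key} give $\int g\,d\mu\le A(1+\|V_g\|_*)$ for $g\in\G$. Let $g=g_\omega^+$, where $\omega$ is an Arens--Singer measure. Choose finitely many $\alpha_k\ge0$ with
$$\sum2^{-k}\alpha_k^p\le1,\qquad\sum\alpha_kV_g(2^{-k})=\|V_g\|_*.$$
Put $K=A\sum\alpha_kK_{2^{-k}}$, using Lemma \ref{l:maj}\,b) with $n=2$. Then $\int g\,d\mu\le A+\int K\,d\omega$. For $2^{-l-1}<1-r\le2^{-l}$,
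$$2^{-l/p}m_p(r,K)\le C\sum_k2^{-|k-l|/p}\,2^{-k/p}\alpha_k.$$
By Young's inequality, $\|K\|_{L^p(\D)}\le C$. The harmonic case of Lemma \ref{l:dual} and Fatou's lemma finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:stolz}]
Put
$$b_k=\bigl(\ell(2^{-k})^q2^{-k\delta}\bigr)^{1/(q+\delta)},\qquad I_n=\sum_{k=0}^nb_k.$$
As $\lambda$ is doubling, $I_{n+1}\le CI_n$ and $I_n\asymp J_\delta(\exp(-2^{-n}))$. The part of $\triangle(\xi)$ with $y\le1$ lies in $\{|x-\xi|\le Cy\}$ modulo $2\pi$. There $Ph(x+iy)\asymp Ph(\xi+iy)$ for $h\ge0$.

i) Fix $n$. Let $R_0=\infty$ and $R_k=2^{-k}I_n/b_k$ for $1\le k\le n$. Define
$$h(x)=\ve\min\{2^{-k}:0\le k\le n,\ \operatorname{dist}(x,F)\le R_k\}.$$
For $\xi\in F$ we have $h(t)/\ve\le2^{-n}+\sum_{k=1}^n2^{-k}\chi_{\{|t-\xi|>R_k\}}$. So for $y\ge2^{-n}$
$$\int_\R\frac{h(t)\,dt}{(t-\xi)^2+y^2}\le\ve\Bigl(\pi+2\sum_{k=1}^n\frac{2^{-k}}{R_k}\Bigr)\le\ve(\pi+2).$$
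If $\ve$ is small, independently of $n$, then $Ph\le y/2$ on $T_n=\triangle(F)\cap\{2^{-n}\le y\le1\}$. Apply \eqref{e:J} to the single radius $e^{-h}$ and to the restriction of $\mu_u$ to $\{y\le1\}$. We obtain
$$\int_{T_n}y\,d\mu_u\le C+C\sum_{k=0}^n\ell(2^{-k})\|\chi_{\{h=\ve2^{-k}\}}\|_q\le C+C\sum_{k=1}^n\ell(2^{-k})R_k^{\delta/q}.$$
Since $\ell(2^{-k})R_k^{\delta/q}=b_kI_n^{\delta/q}$, the right-hand side is $O(I_n^{1+\delta/q})$.

ii) We verify \eqref{e:J}. Let $d_0=\ell(1)$ and $d_k=\ell(2^{-k})-\ell(2^{1-k})$ for $k\ge1$. Put
$$b_k'=(d_k^q2^{-k\delta})^{1/(q+\delta)},\qquad I_n'=\sum_{k=0}^nb_k',\qquad\ve_k=\frac{b_k'}{I_k'},\qquad R_k=\frac{2^{-k}}{\ve_k},$$
with $R_k=\infty$ if $\ve_k=0$. From $b_k'\le b_k\le\sum_{j\le k}b_j'2^{-(k-j)\delta/(q+\delta)}$ we get $I_n'\asymp I_n$. Hence $\log(I_k'/I_{k-1}')\le C\ve_k$.

Fix $\rho=e^{-h}$ and $\xi$. Let $n\ge0$ be the largest integer such that $Ph<y$ at some point of $\triangle(\xi)$ with $y\le2^{-n}$. If there is no such integer, then $N(\rho,\mu_\xi)\le C$. Otherwise
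$$N(\rho,\mu_\xi)\le C(I_n')^{1+\delta/q},\qquad\int_\R\frac{h(t)\,dt}{(t-\xi)^2+4^{-n}}\le C.$$
Call an index $k$, $1\le k\le n$, \emph{good} if $R_k\le1$ and $h<2^{-k}$ on at least half of $[\xi-R_k,\xi+R_k]$. Call it \emph{bad} otherwise. We have $h\ge\sum_k2^{-k-1}\chi_{\{h\ge2^{-k}\}}$ and $R_k\ge2^{-n}$. So each bad $k$ with $R_k\le1$ contributes at least $\ve_k/4$ to the last integral. If $R_k>1$, then $\ve_k<2^{-k}$. Thus $\sum_{\rm bad}\ve_k\le C$.

Let $l\ge0$ be the least integer such that the sum of $\ve_k$ over the good $k>l$ is at most $1$. Then $\sum_{l<k\le n}\ve_k\le C$, and so $I_n'\le CI_l'$. Either $l=0$, or the sum of $\ve_k$ over the good $k\ge l$ exceeds $1$. In both cases
$$(I_n')^{1+\delta/q}\le C+C\sum_{\rm good}\ve_k(I_k')^{1+\delta/q}=C+C\sum_{\rm good}d_kR_k^{\delta/q}.$$
Consequently, for all $\rho$ and $\xi$,
$$N(\rho,\mu_\xi)\le C+C\sum_{k\ge1,\ R_k\le1}d_kR_k^{\delta/q}\,\frac1{R_k}\int_{\xi-R_k}^{\xi+R_k}\chi_{\{h<2^{-k}\}}\,dt.$$

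Sum this over $\rho_1,\dots,\rho_m$ and integrate against $\sigma$. For $R\le1$ the function $t\mapsto\sigma([t-R,t+R])/R$ has $L^1$ norm $O(1)$ and $L^\infty$ norm $O(R^{-\delta})$. Its $L^p$ norm is therefore $O(R^{-\delta/q})$. By H\"older's inequality,
$$\sum_{j=1}^mN(\rho_j,\mu)\le Cm+C\sum_{k\ge1}d_k\|\nu(e^{-2^{-k}},\cdot)\|_q\le Cm+C\int_0^1\|\nu(r,\cdot)\|_q\,d\lambda(r).$$
It remains to apply Theorem \ref{t:sub}.
\end{proof}

\section{Examples}

{\bf Example 1.} Let $1<p\le\infty$, $0<\alpha<1/q$ and $\lambda(r)=(1-r)^{-\alpha}$. Put $\delta=\alpha q$, so that $J_\delta(r)=\log\frac e{1-r}$. Let $F\subset[0,1]$ be the symmetric Cantor set whose $n$th generation consists of $2^n$ intervals of length $l_n=2^{-n/(1-\delta)}$. Let $\sigma$ be its natural measure. Then $F$ and $\sigma$ satisfy the assumptions of Theorem \ref{t:stolz}.

Fix $\gamma\ge0$. For every $n\ge1$ and every left endpoint $x$ of an interval of generation $n$, place a point of multiplicity $[n^\gamma l_n^{-\delta}]$ at $(1-l_n)e^{ix}$. Call the resulting sequence $Z_\gamma$. Since $2^nl_n=l_n^\delta$, the Blaschke sum over the first $n$ generations is comparable to $n^{1+\gamma}$. Also $Z_\gamma=\int\mu_\xi\,d\sigma(\xi)$, where $\mu_\xi$ gives the mass $2^n[n^\gamma l_n^{-\delta}]$ to the point of generation $n$ whose interval contains $\xi$. By Theorem \ref{t:stolz},
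\begin{center}
$Z_\gamma$ is a zero set for $\A_p(\lambda)$ if and only if $\gamma\le\alpha$.
\end{center}

Take $p=\infty$ and $\gamma=\alpha$, and let $F_n$ be the set of left endpoints of generation $n$. Its complementary arcs satisfy $\sum|I|^{1-\alpha}\asymp n$, whereas the Blaschke sum over $\triangle(F_n)$ is at least $cn^{1+\alpha}$. Thus the direct analogue of Theorem~B, with $\sum|I|^{1-\alpha}$ on the right, fails for every $\alpha\in(0,1)$. The local condition of Theorem~A is not necessary either.

\medskip
{\bf Example 2.} We show that the last assertion of Theorem \ref{t:an} can fail without doubling. Let $p=\infty$ and $s_k=2^{-k^2}$. Take integers $n_0=1$ and $n_k\ge2n_{k-1}$. Let $\ell$ be continuous and nonincreasing, with $\ell=1$ on $[3s_1,\infty)$ and $\ell=n_k$ on $[3s_{k+1},2s_k]$. Put $\lambda(e^{-s})=\ell(s)$. Let $Z$ consist of the points $e^{-s_k}$, $k\ge1$, with multiplicities $n_k$.

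If $Ph(is_k)<s_k$, then $h<2\pi s_k$ on at least half of $[-s_k,s_k]$. Hence
$$N(e^{-h},Z)\le\sum_kn_k\,\bigl|\{x\in[-\pi,\pi]:h(x)<2\pi s_k\}\bigr|\le2\int_{-\pi}^{\pi}\ell(h(x)/\pi)\,dx.$$
By Corollary \ref{c:max}, some $f\in\A_\infty(\lambda)$ vanishes on $Z$.

Suppose that $f$ has no other zeros and $f(0)=1$. For all large $k$ we have $\log|f|\le k\ell(y/k)$. Put $v=n_k^{-1}\log|f|$ and $t=n_{k-1}/n_k$. In the disc $\{y>s_k/2\}$ the function $v$ has the following properties:
\begin{itemize}
\item $v(0)=0$ and $v\le k$;
\item $v\le kt$ for $y>3ks_k$;
\item $\mu_v$ is the unit mass at $e^{-s_k}$ plus a measure of mass at most $2t$.
\end{itemize}
For fixed $k$ no such subharmonic function exists when $t$ is small enough. Indeed, a limit of such functions as $t\to0$ would vanish near the origin by the maximum principle. It would also be harmonic except for a logarithmic pole at $e^{-s_k}$, contrary to the uniqueness theorem for harmonic functions. So, if the $n_k$ grow fast enough, $Z$ lies in a zero set for $\A_\infty(\lambda)$ but is not itself a zero set.

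\end{document}
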